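# Cartesian squares of Chacon's map and of typical surface flows are not loosely Bernoulli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cartesian square of Chacon's transformation is not loosely Bernoulli. We prove the same for almost every interval exchange of genus at least two, and for every special flow over it whose roof is mildly regular. Logarithmic and power singularities are allowed, so this covers typical smooth area-preserving flows in higher genus. For typical interval exchanges and translation flows, Ratner's invariant of the $k$-th Cartesian power is exactly $k-1$, so the powers are pairwise Kakutani inequivalent.

## 1. Introduction

An ergodic system is *standard* (zero-entropy loosely Bernoulli) if it is Kakutani equivalent to an irrational rotation or linear flow [Ka, Fe]. Systems of finite rank are standard [ORW]. These include Chacon's map and ergodic interval exchanges, so special flows over them are standard too. A basic problem is to decide when the Cartesian square of a standard system is standard.

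**Previous results.** There are specially constructed systems with standard square, due to Katok, Gerber [Ge], Gerber–Kunde [GK] and Trujillo [T]. The main results in the other direction are the following.

- Ratner [R1] proved that the square of the horocycle flow is not standard. She introduced an invariant $e$ that separates its powers [R2]. Kanigowski–Vinhage–Wei [KVW] and Lindenstrauss–Wei [LW] developed this into a rigidity theory for unipotent flows.
- Ornstein–Rudolph–Weiss [ORW] built a rank-one map with nonstandard square. Kanigowski–de la Rue [KR] built two different staircase maps with nonstandard product.
- Kanigowski–Wei [KW] proved nonstandardness for products of two Kochergin flows on the torus with *different* exponents. Wei [W] bounded $e$ for these products and obtained infinitely many inequivalent non-smooth examples.

These results rely on progressive shearing of nearby orbits or on specially chosen spacers. To our knowledge, the question was open for Chacon's map, for typical interval exchanges and translation flows, and for typical smooth surface flows.

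Chacon's map is the weakly mixing rank-one map with blocks $B_0=0$ and $B_{n+1}=B_nB_n1B_n$.

**Theorem A.** *The Cartesian square of Chacon's map is not standard.*

Call a positive $f\in L^1[0,1)$ *admissible* if, for some $a>0$, there are step functions $f_M$ with at most $M$ steps such that
$$|f_M|\le M,\qquad \|f-f_M\|_1=O(M^{-a}).$$
Positive Hölder functions and positive functions of bounded variation are admissible. So is every positive $f$ that is $C^1$ off a finite set $Z$ and satisfies $|f'(x)|\le C\operatorname{dist}(x,Z)^{-1-b}$ with $b<1$. We write $T^f$ for the special flow over $T$ with roof $f$.

**Theorem B.** *Let $\pi$ be an irreducible permutation of genus at least two. For Lebesgue almost every length vector, the corresponding interval exchange $T$ has the following properties.*

1. *$e(T^{\times k})=k-1$ for all $k\ge1$.*
2. *If $f$ is admissible and $T^f$ is weakly mixing, there are $c,C>0$ such that $c(k-1)\le e((T^f)^{\times k})\le Ck$ for all $k\ge 1$.*
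3. *If moreover $f$ is constant on each exchanged interval, then $e((T^f)^{\times k})=k-1$.*

*In particular, $T\times T$ is not standard, and $T^f\times T^f$ is not standard for any admissible $f$.*

The last assertion needs no weak mixing hypothesis, since without it the square is not ergodic. The exceptional set of length vectors does not depend on $f$.

By [AF], part 3 applies to almost every translation flow of genus at least two. Part 2 covers the roofs of smooth area-preserving flows with simple or multiple saddles (local Hamiltonian $\operatorname{Im}z^m$), which have logarithmic or power singularities [Ko]. So the square of a typical minimal such flow of genus at least two is not standard. If the flow is weakly mixing, its powers are smooth flows in infinitely many Kakutani classes. This settles in higher genus the equal-exponent case excluded in [KW, W]. We do not treat the torus, and we do not compute $e$ for the powers of Chacon's map.

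**Method.** A matching of two orbits of a square involves four orbits. We attach a coordinate to each and add them with signs $+,-,-,+$. Throughout, $\sum\pm$ denotes this signed sum. The unknown reparametrization cancels to first order, and we study the digits of what remains.

For Chacon's map, a positive density of nontrivial digits propagates from large scales to small ones. For interval exchanges, sparseness of the digits propagates from small scales to large ones.

Section 4 uses versions of the Franks–Fathi map to the Jacobian torus [Fa] and of Bufetov's cocycles [B]. Its counting argument is of Erdős–Kahane type (compare [BS] and the parameter exclusion in [AF]). Section 3 is independent of Sections 4–5 and has its own notation.

## 2. Matchings

Let $\psi$ be an ergodic flow and $\mathcal P$ a finite partition. Points $x,y$ are *$\varepsilon$-matchable on $[0,R]$* if there are sets $A,A'\subset[0,R]$ of measure greater than $(1-\varepsilon)R$ and an increasing absolutely continuous bijection $g:A\to A'$ such that
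$$|g'-1|<\varepsilon,\qquad \mathcal P(\psi_sx)=\mathcal P(\psi_{g(s)}y)\quad(s\in A).$$
The points $\varepsilon$-matchable to a given point form a *ball*. Composing matchings shows that two points in one ball are $5\varepsilon$-matchable. Let $K_R(\varepsilon,\mathcal P)$ be the least number of balls covering measure greater than $1-\varepsilon$. Ratner's invariant is
$$e(\psi)=\sup_{\mathcal P}\ \sup_{\varepsilon>0}\ \liminf_{R\to\infty}\frac{\log K_R(\varepsilon,\mathcal P)}{\log R}.$$
For a map, we use its unit suspension. By [R2], $e$ is a Kakutani invariant, it vanishes on standard systems, and it can be computed along any increasing generating sequence of partitions.

We also use the following property of standard maps [Fe, ORW]. For every $\mathcal P$ and $\varepsilon$, and all large $n$, there is a set of measure greater than $1-\varepsilon$ in which any two $n$-names have a common subsequence of length greater than $(1-\varepsilon)n$. Such a subsequence gives an $\varepsilon$-matching, by piecewise translations, in any constant suspension.

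**Lemma 2.1.** *For every $\varepsilon>0$ there is $\varepsilon'>0$ with the following property. If $x,y$ are $\varepsilon'$-matchable on $[0,R]$, there are a Lipschitz map $g:\mathbb R\to\mathbb R$ with $|g'-1|\le\varepsilon$ and a set $A\subset[0,R]$ with $|A|\ge(1-\varepsilon)R$, such that $g(A)\subset[0,R]$ and $\mathcal P(\psi_sx)=\mathcal P(\psi_{g(s)}y)$ on $A$.*

We call $(g,A)$ an *$\varepsilon$-regular matching*.

*Proof.* Put $\kappa=\sqrt{\varepsilon'}$. Discard the points of $A$ lying in an interval $J\subset[0,R]$ with $|J\setminus A|>\kappa|J|$. Discard also the preimages of the analogous points of $A'$. By the maximal inequality, this removes measure $O(\kappa R)$. For remaining points $s<s'$,
$$(1-\varepsilon')(1-\kappa)\le\frac{g(s')-g(s)}{s'-s}\le\frac{1+\varepsilon'}{1-\kappa}.$$
Pass to a compact subset of nearly the same measure, interpolate linearly in its gaps, and extend with slope one. ∎

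## 3. Chacon's map

In this section $\|\cdot\|$ is the distance to $\mathbb Z$, and $c,C$ are absolute positive constants. We write $\mathbb E_J$ and $\mathbb P_J$ for the mean and the normalized measure on an interval $J$. A *triadic interval* has the form $[m3^n,(m+1)3^n)$.

Let $\chi$ be the $1$-periodic indicator of $[1/3,2/3)$, and put
$$\sigma(b)=\sum_{n\ge1}\chi(b/3^n).$$
This counts the ternary digits of $\lfloor b\rfloor$ equal to $1$. Adding one to an integer turns its trailing $2$'s into $0$'s and raises at most one other digit. Hence:

> **Carry rule.** If $S$ is a set of integers greater than $n\ge0$, then $\sum_{j\in S}\chi(b/3^j)$ depends only on $\lfloor b/3^n\rfloor$. It changes by at most $1$ when this integer increases by $1$.

In §3.3 we show that a matching produces Lipschitz functions $b_1,\dots,b_4:\mathbb R\to\mathbb R$ and constants $D,C_0$ such that
$$|b_i'-1|\le\varepsilon,\qquad w:=\sum\pm b_i,\qquad \Big|w-D-\tfrac13\sum\pm\sigma(b_i)\Big|\le C_0.\tag{3.1}$$
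We first study (3.1) on its own. Put
$$X_{i,n}=\chi(b_i/3^n)-\tfrac13,\qquad \xi_n=\sum\pm X_{i,n},\qquad \xi_S=\sum_{n\in S}\xi_n.$$
By the carry rule, on an interval $J$ of length $3^M$ there is a constant $w_J$ with
$$w=w_J+\tfrac13\xi_{[1,M]}+O(1+C_0).\tag{3.2}$$

### 3.1. Moment estimates

**Lemma 3.1.** *Let $\varepsilon$ be smaller than an absolute constant. Let $|J|=3^M$, and let $S,S'\subset\{1,\dots,M\}$.*

*(a) $\mathbb P_J\big(|\sum_{n\in S}X_{i,n}|>t\sqrt{|S|}\big)\le Ce^{-ct^2}$, and the same bound holds for $\xi_S$.*

*(b) $|\mathbb E_J\xi_S|\le C\varepsilon\sqrt{|S|}+C$.*

*(c) $\big|\mathbb E_J[\xi_S\xi_{S'}]-\sum_{n\in S\cap S'}\mathbb E_J\xi_n^2\big|\le C\sqrt\varepsilon\,M+C$.*

*(d) If $n\le M$ and $\|w/3^n\|\ge1/12$ on $J$, then $\mathbb E_J\xi_n^2\ge c$.*

*Proof.* (a) For $b$ uniform modulo $3^M$, the variables $\chi(b/3^n)$ with $n\le M$ are independent with mean $1/3$. The law of $b_i$ modulo $3^M$ has bounded density with respect to the uniform law. Apply Hoeffding's inequality.

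(b) By periodicity, $\int_JX_{i,n}b_i'=O(3^n)$. Sum over $n\in S$. By (a), removing the weight $b_i'$ changes the mean by $O(\varepsilon\sqrt{|S|})$.

(c) The off-diagonal part of $\xi_S\xi_{S'}$ is a signed sum of 32 expressions
$$\Pi=\sum_{n\in S}X_{i,n}Y_n,\qquad Y_n=\sum_{n'\in S',\,n'>n}X_{j,n'},$$
with $S$ and $S'$ possibly interchanged. It suffices to prove
$$|\mathbb E_J[\Pi b_i']|\le C\sqrt\varepsilon\,M+C\qquad\text{and}\qquad\mathbb E_J|\Pi|\le CM.$$

For the first bound, fix $n'$ and cut $J$ at the points where $b_j\in3^{n'-1}\mathbb Z$. There are $O(3^{M-n'})$ pieces, and $X_{j,n'}$ is constant on each. Except on the two end pieces, $b_i$ increases by $3^{n'-1}(1+O(\varepsilon))$. For $n<n'$, the period $3^n$ divides $3^{n'-1}$. So on such a piece,
$$\Big|\int X_{i,n}b_i'\Big|\le C\min(3^n,\varepsilon3^{n'}).$$
The sum over $n<n'$ is $O(\sqrt\varepsilon\,3^{n'})$. The end pieces contribute $O(3^{n'})$. Summing over the pieces and over $n'$ gives the first bound.

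For the second, enlarge $J$ so that $b_i(J)$ is a union of at most three triadic intervals of length $3^M$, and use $b_i$ as the variable. Let $\bar Y_n$ be the average of $Y_n$ over triadic intervals of length $3^n$. The carry rule gives $|Y_n-\bar Y_n|\le2$.

The function $X_{i,n}\bar Y_n$ has mean zero on triadic intervals of length $3^n$ and is constant on those of length $3^{n-1}$. These functions are therefore orthogonal. By (a), each has mean square $O(M)$. Thus $\Pi$ has mean square $O(M^2)$.

(d) Split $J$ into intervals $[s_0,s_0+3^n)$. On each, write $s=s_0+3^nt$ and $\vartheta_i=b_i(s_0)/3^n$. Outside a set of $t\in[0,1)$ of measure $O(\varepsilon)$, the function $\xi_n$ equals $\sum\pm\chi(\vartheta_i+t)$.

The $m$-th Fourier coefficient of the latter function is $\hat\chi(m)q_m$, where $q_m=\sum\pm z_i^m$ and $z_i=e^{2\pi \mathrm i\vartheta_i}$. Both $\hat\chi(1)$ and $\hat\chi(2)$ are nonzero. Moreover,
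$$2(z_1z_4-z_2z_3)=q_1(z_1+z_2+z_3+z_4)-q_2,$$
and $|z_1z_4-z_2z_3|\ge4\|w(s_0)/3^n\|\ge1/3$. So $|q_1|+|q_2|\ge c$, and Bessel's inequality proves (d). ∎

### 3.2. Propagation of digits

Let $\mathcal B_l=(9^{l-1},9^l]\cap\mathbb Z$. For a large absolute integer $r$, fixed in the next lemma, set
$$\beta=3^{-10r},\qquad \varepsilon=\beta^4.$$
Call a real number $x$ *$l$-rich* if $\|x/3^n\|\ge1/6$ for at least $\beta9^l$ values of $n\in\mathcal B_l$.

The key point is that richness $\beta$ forces fluctuations of relative size about $\sqrt\beta$, which is much larger than $\beta$.

**Lemma 3.2.** *If $r$ is large enough, the following holds for all $l\ge l(C_0)$. Let $J$ be an interval of length $3^{9^l}$ such that $w(s)$ is $l$-rich for some $s\in J$. Then*
$$\mathbb E_J\|w/3^{l+r}\|\ge4\beta.$$

*Proof.* Put $M=9^l$. By (3.2), $w$ varies by $O(M+C_0)$ on $J$, while $3^n>3^{M/9}$ for $n\in\mathcal B_l$. So for large $l$ there is $S\subset\mathcal B_l$ with $|S|=\beta M$ and $\|w/3^n\|\ge1/12$ on $J$ for all $n\in S$. Define
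$$U=\xi_{[1,M]}/\sqrt M,\qquad Y=\xi_S/\sqrt{\beta M}.$$
By Lemma 3.1, both have Gaussian tail bounds with absolute constants. For $r$ large and then $l$ large, the same lemma gives
$$\mathbb E_J[UY]\ge c\sqrt\beta=c3^{-5r},\qquad |\mathbb E_JY|\le\beta.$$

By (3.2), $w/3^{l+r}$ agrees modulo one with
$$Z=z_0+3^{-r-1}U,$$
up to an error $O((1+C_0)3^{-l})$, where $z_0\in[-1/2,1/2]$ is a constant.

Let $\mathcal E$ be the event $|U|,|Y|\le3^{r-1}$. On $\mathcal E$ we have $|Z|\le11/18$, and hence $|Z|\le2\|Z\|$. The tail bounds give $\mathbb E_J[|ZY|1_{\mathcal E^c}]\le Ce^{-c9^r}\le\beta$. Therefore
$$2\cdot3^{r-1}\,\mathbb E_J\|Z\|\ \ge\ \mathbb E_J[ZY1_{\mathcal E}]\ \ge\ c3^{-6r}-2\beta.$$
For large $r$ this gives $\mathbb E_J\|Z\|\ge c3^{-7r}\ge5\beta$. The lemma follows for large $l$. ∎

Fix $r$, $\beta$ and $\varepsilon$ from now on.

**Proposition 3.3.** *For every sufficiently large $l_0$, depending only on $C_0$, the following holds. Let $l_1\ge l_0$, $L=9^{l_1}-r$ and $N=9^L$. Suppose that $w(s)$ is $l$-rich for all $s\in[0,3^N)$ and all $l_1<l\le L$. Then $w(s)$ is $l_0$-rich for at least half of all $s\in[0,3^N)$.*

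*Proof.* Work with normalized measure on $[0,3^N)$, and put $d_j=\|w/3^j\|$. For $9^{l_0-1}<j\le9^{l_1}$, let $\mathcal G_j$ be the partition into triadic intervals of length $3^{9^{j-r}}$. Put
$$\zeta_j=d_j-\mathbb E[d_j\mid\mathcal G_j].$$

Let $j'<j$, and consider an atom of $\mathcal G_{j'}$. By (3.2) and Lemma 3.1(a), $w$ is within $C3^{j'}$ of a constant there, in normalized $L^2$ norm. So $\zeta_j$ is within $C3^{j'-j}$ of a constant. Since $\zeta_{j'}$ is bounded and has mean zero on the atom, $|\mathbb E\zeta_j\zeta_{j'}|\le C3^{j'-j}$. Chebyshev's inequality gives
$$\mathbb P\Big(\Big|\sum_{j\in\mathcal B_l}\zeta_j\Big|>\beta9^l\Big)\le C\beta^{-2}9^{-l}.$$
For large $l_0$, at least half of all $s$ avoid these events for every $l_0\le l\le l_1$. Fix such an $s$.

We show by downward induction that $w(s)$ is $l$-rich for these $l$. If $j\in\mathcal B_l$, then $l<j-r\le L$, so $w(s)$ is $(j-r)$-rich. Lemma 3.2 gives $\mathbb E[d_j\mid\mathcal G_j](s)\ge4\beta$. Hence
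$$\Sigma:=\sum_{j\in\mathcal B_l}d_j(s)\ge\big(\tfrac{32}9-1\big)\beta9^l\ge\beta9^l+1.$$
Let $q$ be the number of $j\in\mathcal B_l$ with $d_j(s)\ge1/6$. For the other $j$ we have $d_j=d_{j-1}/3$. Thus $\Sigma\le\frac13(\Sigma+\frac12)+\frac q2$, which implies $q\ge\Sigma-1\ge\beta9^l$. ∎

### 3.3. Proof of Theorem A

**Coordinates.** The $n$-th tower of Chacon's map $T$ has $h_n=(3^{n+1}-1)/2$ levels, each of measure $\frac23 3^{-n}$. Number the positions and the zeros of $B_\infty=\lim B_n$ starting from $0$. The zero with index $a=\sum a_i3^i$ is at position
$$\sum_i\big(a_ih_i+1_{\{a_i=2\}}\big)=\tfrac32\big(a-\tfrac13\sigma(a)\big).$$
Let each symbol last time $2/3$, and define
$$\alpha(u)=\max\{a\in\mathbb Z:\ a-\sigma(a)/3\le u\}.$$
For $u\ge0$, this is the index of the last zero reached by time $u$.

We have $\alpha(u)=u+\sigma(\alpha(u))/3+O(1)$. The carry rule then gives $\alpha(u+t)-\alpha(u)=t+O(\log t)$ for $t\ge2$. Interpolating $\alpha$ linearly between the multiples of a large constant, we get a function $\tilde\alpha$ with
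$$|\tilde\alpha'-1|\le\varepsilon/3,\qquad|\tilde\alpha-\alpha|\le C_0/4,\qquad\big|\tilde\alpha(u)-u-\tfrac13\sigma(\tilde\alpha(u))\big|\le C_0/4.$$
Here $C_0$ depends only on $\varepsilon$. Choose $l_0$ as in Proposition 3.3, and so large that $6C_0<3^{9^{l_0-1}}$. Put $j_0=9^{l_0}$.

**The partition.** Label a point in level $p$ of a tower of order $n\ge j_0$ by $\alpha(2p/3)$ modulo $3^{j_0}$. The label does not depend on $n$, because $B_n$ starts with a zero and contains $3^n$ zeros. Let $\mathcal P$ be the partition of the square by pairs of labels.

**Four points.** Suppose that $T\times T$ is standard. Take $l_1$ very large, and define $L,N$ as in Proposition 3.3. Choose $x_1,\dots,x_4$ independently and uniformly from the lowest $3^{N+1}$ levels of tower $N+2$. This set has measure $2/9$. Let $p_i$ be the level of $x_i$, and put $D=\frac23\sum\pm p_i$.

Consider $\mathcal P$-names of length $\lceil\frac32 3^N\rceil$. The corresponding orbit segments stay in the tower. By standardness and Lemma 2.1, with probability at least $1/2$ the pairs $(x_1,x_2)$ and $(x_3,x_4)$ have an $(\varepsilon/3)$-regular matching $(g,A)$ of these names.

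The integer $3D$ is uniform modulo $3^{N+1}$. So the variables $\chi(D/3^n)$, $1\le n\le N$, are independent with mean $1/3$. By Chebyshev's inequality, with probability $1-O(9^{-l_1})$,
$$\#\{9^l/2<n\le9^l:\ \chi(D/3^n)=1\}\ge\beta9^l\qquad(l_1<l\le L).\tag{3.3}$$
Fix points with both properties.

**The contradiction.** Put $b_i(s)=\tilde\alpha(\frac23p_i+s)$ for $i=1,2$, and $b_i(s)=\tilde\alpha(\frac23p_i+g(s))$ for $i=3,4$. These functions satisfy (3.1).

On $[0,3^N)$ we have $\sigma(b_i)=O(N)$, so $|w-D|=O(N)$. Every $n$ in (3.3) exceeds $4L$, so $3^n>N^2$. Thus (3.3) makes $w(s)$ $l$-rich for all $s\in[0,3^N)$ and all $l_1<l\le L$. By Proposition 3.3, $w(s)$ is $l_0$-rich at least half of the time.

For $s\in A$, however, the labels agree, so $w(s)$ lies within $C_0$ of $3^{j_0}\mathbb Z$. Then $\|w(s)/3^n\|<1/6$ for every $n\in\mathcal B_{l_0}$, and $w(s)$ is not $l_0$-rich. Since $A$ fills more than half of $[0,3^N)$, this is a contradiction. ∎

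## 4. Interval exchanges and the Jacobian torus

### 4.1. Standard facts

Let $\pi$ have $d$ letters and genus $\mathfrak g\ge2$. Its intersection matrix $\Omega_\pi$ has rank $2\mathfrak g$. Put
$$\mathcal K=\ker\Omega_\pi,\qquad H=\mathcal K^\perp,\qquad V=\mathbb R^d/\mathcal K.$$
Let $\Lambda$ be the image of $\mathbb Z^d$ in $V$, and let $\mathbb J=V/\Lambda$. The dual lattice is $\Lambda^*=\mathbb Z^d\cap H$. We write $\|\cdot\|$ for the quotient Euclidean norm on $V$, and for the distance to $0$ in $\mathbb J$.

We use the first return $\mathcal R$ of Rauzy–Veech renormalization to a precompact section of the space of zippered rectangles ([V1]; [AGY, §§3–4]). It is an invertible ergodic map of a probability space $(\Xi,\mathbb P)$. Write $\omega_n=\mathcal R^n\omega$. The following facts are known.

**(R1)** Each $\omega\in\Xi$ gives a unit-area translation surface $\mathcal M$. Its vertical flow $\varphi$ is the special flow over an exchange $T$ of $I=[0,1)$, with permutation $\pi$, lengths $\lambda(\omega)$ and heights $h(\omega)\in H$. All coordinates of $\lambda$ and $h$ lie between two positive constants.

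The law of $(\lambda,h)$ has bounded density with respect to $d\lambda\,dh$, where $h$ ranges over the hyperplane $\langle\lambda,h\rangle=1$ in $H$. Indeed, $\mathbb P$ comes from Lebesgue measure in the zippered-rectangle coordinates $(\lambda,\tau)$, these are bounded on the section, and $h=-\Omega_\pi\tau$.

The law of $\lambda$ is equivalent to Lebesgue measure on a subsimplex $\Delta_*$. Almost every exchange with permutation $\pi$ has a Rauzy–Veech induced map with permutation $\pi$ and normalized lengths in $\Delta_*$.

**(R2)** For each $n\in\mathbb Z$, the surface of $\omega_n$ is identified with $\mathcal M$, preserving area and dividing vertical time by a number $L_n$. Here $L_0=1$ and $L_{n+1}\ge2L_n$. The $d$ rectangles of $\omega_n$ are the *towers of level $n$*.

Tower $j$ of level $n$ passes $(A_n)_{ij}$ times through tower $i$ of level $n-1$, where $A_n=A(\omega_{n-1})\in SL_d(\mathbb Z)$. Both $A(\omega)$ and $\lambda(\omega_1)$ depend only on $\lambda(\omega)$. The matrix $A$ preserves $\mathcal K$ and is the product of a fixed positive matrix and a nonnegative one. The function $\log\|A\|$ is integrable. With $B_0=\mathrm{Id}$ and $B_n=B_{n-1}A_n$,
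$$B_n^{\mathsf T}h=L_nh(\omega_n),\qquad B_n^{-1}\lambda=\lambda(\omega_n)/L_n.$$
For $n\ge0$, the towers of level $n$ cut $I$ into $O(L_n)$ intervals of length at most $1/L_n$. We call these intervals *floors*.

**(R3)** The cocycle $B_n^{-1}$ has zero Lyapunov exponents on $\mathcal K$. On $V$ its exponents are $\pm\theta_i$, where $\theta_1>\theta_2\ge\dots\ge\theta_{\mathfrak g}>0$. Also $L_n=e^{\theta_1n+o(|n|)}$. See [V2, Z, Fo].

**(R4)** Almost surely, $\varphi$ and $T$ are weakly mixing. So is almost every exchange with permutation $\pi$. See [AF].

Put $\|v\|_n=\|B_n^{-1}v\|$, on both $V$ and $\mathbb J$, and put $\theta=\theta_{\mathfrak g}$. Oseledets' theorem gives an equivariant splitting $V=E^+\oplus E^-$. Its projections satisfy, for $n\le m$,
$$\|P^+v\|_m\le e^{-\theta(m-n)+o(|m|+|n|)}\|v\|_n,\qquad \|P^-v\|_n\le e^{-\theta(m-n)+o(|m|+|n|)}\|v\|_m.\tag{4.1}$$
In upper bounds, $e^{o(m)}$ denotes a quantity at most $C(\omega,\kappa)e^{\kappa m}$ for every $\kappa>0$. For example, $\|A_n\|\le e^{o(|n|)}$. We ignore the null set of orbits that meet a singularity, and we write $S_n$ for Birkhoff sums of $T$.

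**Lemma 4.1.** *For almost every $\omega$ and every admissible $f$, there is $\gamma<1$ such that $S_nf(x)=n\int f+O_x(n^\gamma)$ for almost every $x$.*

*Proof.* The matrices $A_j$ contract the Hilbert metric uniformly. So a complete passage through a tower of level $2j$ visits each floor of level $j$ with frequency equal to its length times $1+O(e^{-cj})$.

Any interval is a union of floors of level $j$, up to two floors. Any orbit segment consists of complete passages of level $2j$ and $O(L_{2j})$ further points. Take $j$ maximal with $L_{2j}\le\sqrt n$. This gives $S_n1_J=n|J|+O(n^{1-\kappa})$ for some $\kappa>0$, uniformly over intervals $J$ and starting points.

For $2^{l-1}<n\le2^l$, take $M=\lceil2^{\kappa l/4}\rceil$. Then $S_nf_M=n\int f_M+O(M^2n^{1-\kappa})$. By Markov's inequality and Borel–Cantelli, almost every $x$ satisfies $S_{2^l}|f-f_M|(x)\le l^22^lM^{-a}$ for all large $l$. Together these bounds prove the lemma. ∎

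### 4.2. A map to the torus

Let $c_n(p,t)\in V$ be the additive cocycle over $\varphi$ that increases at constant speed in tower $i$ of level $n$, gaining $B_ne_i$ during a complete passage. Thus $c_0$ is the vector counting visits to the exchanged intervals, up to a bounded error, and $\langle c_0(p,t),h\rangle=t$.

**Lemma 4.2.** *For almost every $\omega$, there are measurable maps $F:\mathcal M\to\mathbb J$ and $\Phi:\mathcal M\times\mathbb R\to E^+$ with the following properties.*

*(a) $F(\varphi_tp)=F(p)+\Phi(p,t)$, and $\sup_p\|\Phi(p,t)\|\to0$ as $t\to0$.*

*(b) $F_\omega=B_nF_{\omega_n}$ and $\Phi_\omega(p,L_nt)=B_n\Phi_{\omega_n}(p,t)$.*

*(c) $\langle\Phi(p,t),h\rangle=t+O(1)$, and $\|\Phi(p,t)\|_m\le C|t|/L_m+e^{o(m)}$ for $m\ge0$.*

*(d) If $p$ is in the base of a tower of level $m\ge0$, then $F(\varphi_tp)$ has a lift $v\in V$ with $v=c_0(p,t)+O(1)$ and $\|v\|_m\le C|t|/L_m+e^{o(m)}$.*

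*(e) The image of $F$ has Haar measure zero.*

*Proof.* Write $p=\varphi_{\ell_n}\hat p_n$, where $\hat p_n$ is the foot of $p$ in its tower of level $n$. Put
$$\Delta_n(p)=c_n(\hat p_n,\ell_n)-c_{n-1}(\hat p_n,\ell_n).$$
This function vanishes at the bottom and top of each tower of level $n$. It is Lipschitz along the flow, and
$$\|\Delta_n\|_{n-1}\le C\|A_n\|,\qquad c_n(p,t)-c_{n-1}(p,t)=\Delta_n(\varphi_tp)-\Delta_n(p).$$
By (4.1), the series
$$\Theta_m=\sum_{n>m}P^-\Delta_n-\sum_{n\le m}P^+\Delta_n$$
converges uniformly, and $\sup\|\Theta_m\|_m\le e^{o(|m|)}$. Since $\Theta_{m-1}-\Theta_m=\Delta_m$, the expressions
$$F(p)=c_m(\hat p_m,\ell_m)+\Theta_m(p)\bmod\Lambda,\qquad \Phi(p,t)=c_m(p,t)+\Theta_m(\varphi_tp)-\Theta_m(p)$$
do not depend on $m$. This gives (a), (b) and (c). Letting $m\to\infty$ in (c) and using (4.1), we get $P^-\Phi=0$.

For (d), note that $\Theta_0(p)=\Theta_m(p)$. So we can take
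$$v=c_0(p,t)+\Theta_0(\varphi_tp)=c_m(p,t)+\Theta_m(\varphi_tp).$$

For (e), the image of $F$ lies in $P^-\Theta_0(I)+E^+$ modulo $\Lambda$. On $I$ we have $\Theta_0=\sum_{n=1}^m\Delta_n+\Theta_m$, and the sum is constant on each floor of level $m$. So $P^-\Theta_0(I)$ is covered by $O(L_m)$ balls in $E^-$ of $\|\cdot\|_m$-radius $e^{o(m)}$. Their total volume is at most
$$\exp\big(\theta_1m-(\theta_1+\dots+\theta_{\mathfrak g})m+o(m)\big).$$
This tends to zero because $\mathfrak g\ge2$. ∎

The next lemma says that a signed sum $\sum\pm F$ can be nearly constant along orbits only if it is close to a fixed finite subgroup.

**Lemma 4.3.** *There is an integer $Q\ge1$ with the following property. For each $\delta>0$ there is a measurable, almost everywhere finite function $K_\delta(\omega,p,p')$ such that the following holds.*

*Let $K\ge K_\delta(\omega,p_1,p_2)$ and $K\ge K_\delta(\omega,p_3,p_4)$. Suppose that for every $t\in[0,K]$ there are $t_1,\dots,t_4$ with*
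$$|t_i-t|\le1/K,\qquad\Big\|\sum\pm\Phi(p_i,t_i)\Big\|\le1/K.$$
*Then $\|Q\sum\pm F(p_i)\|<\delta$.*

*Proof.* Let $\nu$ be the image of area under $F$. Let $\Gamma_\omega\subset\Lambda^*$ be the group generated by $\{q:\hat\nu(q)\ne0\}$. It is nonzero by Lemma 4.2(e), and $\Gamma_{\omega_n}=B_n^{\mathsf T}\Gamma_\omega$ by Lemma 4.2(b). Its real span is therefore an invariant subbundle of $H$.

Almost surely, every nonzero integer vector $q$ has $\langle q,\lambda\rangle\ne0$. Since
$$\langle B_n^{\mathsf T}q,\lambda(\omega_n)\rangle=L_n\langle q,\lambda\rangle,$$
the subbundle has top exponent $\theta_1$. This exponent is simple, so the subbundle contains the corresponding Oseledets line, which is $\mathbb Rh$. By (R1), almost surely $h$ lies in no proper rational subspace of $H$. Hence $\Gamma_\omega$ has finite index in $\Lambda^*$. By ergodicity, the index is a constant $Q$.

Choose finitely many generators $q$ of $\Gamma_\omega$ with $\hat\nu(q)\ne0$, and let $\chi_q$ be the corresponding characters. By weak mixing, for almost every $(p,p')$,
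$$I_q(p,p'):=\frac1K\int_0^K\chi_q\big(F(\varphi_tp)-F(\varphi_tp')\big)\,dt\longrightarrow|\hat\nu(q)|^2\qquad(K\to\infty).$$
By the hypothesis and Lemma 4.2(a), $\sum\pm\Phi(p_i,t)=o(1)$ on $[0,K]$ as $K\to\infty$, uniformly in the points. Hence
$$I_q(p_1,p_2)=\chi_q\Big(\sum\pm F(p_i)\Big)\,I_q(p_3,p_4)+o(1).$$
So every $\chi_q(\sum\pm F(p_i))$ is as close to $1$ as we wish, once $K$ exceeds a threshold for each of the two pairs. Since $Q\Lambda^*\subset\Gamma_\omega$, the conclusion follows. ∎

The map $(\omega,p,p')\mapsto(\omega_1,p,p')$ preserves the measure given by $\mathbb P$ and product area. By Birkhoff's theorem, for almost every $(\omega,p,p')$ and every rational $\delta>0$,
$$\lim_{K\to\infty}\ \lim_{m\to\infty}\frac1m\#\{1\le n\le m:\ K_\delta(\omega_n,p,p')>K\}=0.\tag{4.2}$$

### 4.3. Sparse digits

For $W\in\mathbb J$, let $W^{[n]}\in V$ be a lift of least $\|\cdot\|_n$-norm. This norm is bounded by a constant. The *digits* of $W$ are
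$$a_n=W^{[n]}-W^{[n-1]}\in\Lambda.$$
They satisfy $\|a_n\|_{n-1}\le C_1\|A_n\|$ for a constant $C_1$. If $2\rho$ is the length of a shortest nonzero vector of $\Lambda$, then
$$\|A_n\|\,\|W\|_n<\rho\quad\Longrightarrow\quad a_n=0.\tag{4.3}$$
Call $W$ *$(\beta,m)$-sparse* if at most $\beta m$ of the digits $a_1,\dots,a_m$ are nonzero.

For $0\le n\le m$, let $\mathcal S^\beta_{n,m}$ be the set of sums $\sum_{n<j\le m}a_j$ in which $a_j\in\Lambda$, $\|a_j\|_{j-1}\le C_1\|A_j\|$, and at most $\beta m$ terms are nonzero. For each $\eta>0$ and all sufficiently small $\beta$, almost surely
$$|\mathcal S^\beta_{n,m}|\le e^{\eta m}\qquad\text{for all large }m\text{ and all }0\le n\le m.\tag{4.4}$$
Indeed, the cardinality is at most $\sum_{|J|\le\beta m}\prod_{j\in J}(C\|A_j\|)^d$, where $J\subset\{1,\dots,m\}$. For any $D\ge1$,
$$\sum_{j\in J}\log\|A_j\|\le\beta m\log D+\sum_{j\le m}\log^+(\|A_j\|/D).$$
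Apply Birkhoff's theorem, take $D$ large, and then take $\beta$ small.

**Lemma 4.4.** *Let $0<\gamma<1$. For every sufficiently small $\beta>0$, almost every $\omega$ and all large $m$, the following holds. Suppose that $v\in E^+$, that $W$ and $W'=W+v$ are $(\beta,m)$-sparse, and that*
$$\|v\|_m\le e^{\beta m},\qquad|\langle v,h\rangle|\le L_m^\gamma.$$
*Then $\|v\|_j\le1/m$ for $(1-\beta)m\le j\le m$.*

*Proof.* Put $n=\lceil(1+\gamma)m/2\rceil$ and $\eta=\theta(1-\gamma)/16$. Take $\beta\le(1-\gamma)/8$.

The vectors $u_j=W^{[j]}+v-W'^{[j]}$ belong to $\Lambda$. We have $\|u_m\|_m\le e^{\beta m}+C$ and $u_n-u_m\in\mathcal S^\beta_{n,m}-\mathcal S^\beta_{n,m}$. So $u:=B_n^{-1}u_n$ belongs to
$$\mathcal U_m=B_n^{-1}\Big(\{u'\in\Lambda:\|u'\|_m\le e^{\beta m}+C\}+\mathcal S^\beta_{n,m}-\mathcal S^\beta_{n,m}\Big).$$
This set depends only on $A_{n+1},\dots,A_m$, hence only on $\lambda(\omega_n)$. For small $\beta$, (4.4) gives $|\mathcal U_m|\le e^{\eta m}$ for all large $m$. Also, for large $m$,
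$$|\langle u,h(\omega_n)\rangle|\le C+L_m^\gamma/L_n\le C_2,\tag{4.5}$$
where $C_2$ does not depend on $\omega$.

For fixed $\lambda$ and $u\neq0$, consider the heights $h$ in the bounded region of (R1) that satisfy $|\langle u,h\rangle|\le C_2$. They have measure $O(1/\|u\|)$, since their dilates by factors in $[1,2]$ lie in a bounded part of a slab of that width in $H$.

Consider the event that $|\mathcal U_m|\le e^{\eta m}$ and some $u\in\mathcal U_m$ with $\|u\|>e^{2\eta m}$ satisfies $|\langle u,h(\omega_n)\rangle|\le C_2$. By stationarity and the bounded density in (R1), it has probability $O(e^{-\eta m})$. By Borel–Cantelli, it occurs for only finitely many $m$.

With (4.5), this gives $\|v\|_n\le e^{2\eta m}+C$ for large $m$. For $j\ge(1-\beta)m$ we have $\theta(j-n)\ge6\eta m-\theta$. Since $v\in E^+$, (4.1) finishes the proof. ∎

## 5. Proof of Theorem B

Fix $\omega$ such that the almost sure statements of Section 4 hold at every $\omega_n$, for all rational values of the parameters. Let $f$ be admissible, and rescale time so that $\int f=1$. Let $\psi=T^f$ act on $Y$, and let $b:Y\to I$ be the projection to the base.

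### 5.1. The lower bound

**Proposition 5.1.** *Let $r\in\mathbb R^d$ be a positive vector, viewed as a function constant on each exchanged interval. Suppose that $0\le\gamma_0<1$ and that $S_nf-S_nr=O_x(n^{\gamma_0})$ almost everywhere. Let $k\geq 2$, and let $\mu$ be an ergodic invariant probability for $\psi^{\times k}$ whose projection to $I^k$ is absolutely continuous. Then*
$$e(\psi^{\times k},\mu)\ge(1-\gamma_0)(k-1).$$

*Proof.* For $z\in Y$, let $\mathbf n(z,s)\in\mathbb Z^d$ count the visits to the exchanged intervals along the $T$-orbit from $b(z)$ up to, but excluding, $b(\psi_sz)$. The corresponding vertical time on $\mathcal M$ is $t(z,s)=\langle\mathbf n(z,s),h\rangle$.

Apply Lemma 4.1 to $f$ and to $h$, and use the hypothesis on $r$. We find $\gamma<1$ such that every $z$ above almost every base point satisfies, for some $K$,
$$|t(z,s)-s|\le K(1+s)^\gamma,\qquad|\langle\mathbf n(z,s),r\rangle-s|\le K(1+s)^{\gamma_0}\qquad(s\ge0).\tag{5.1}$$
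By Fubini's theorem, there are $u_1,u_2\in(0,\min_i h_i)$ such that (4.2) holds at $(\varphi_{u_1}x,\varphi_{u_2}x')$ for almost every $(x,x')\in I^2$. Put $u_3=u_1$ and $u_4=u_2$.

**Step 1: the constants and the partition.** Fix rational numbers $\eta>0$ and $\gamma'\in(\gamma,1)$. Choose a small rational $\beta>0$ such that (4.4), and Lemma 4.4 with exponent $\gamma'$, hold for the parameter $3\beta$. Choose $D$ with $\mathbb P(\|A\|>D)<\beta^2/10$, and a positive rational $\delta<\rho/D$.

Let $E$ be the set of $\mathbf z=(z^1,\dots,z^k)\in Y^k$ whose coordinates all satisfy (5.1), and such that
$$\#\{1\le n\le m:\ K_\delta(\omega_n,\varphi_{u_1}b(z^1),\varphi_{u_2}b(z^j))>K\}\le\beta^2m/10\tag{5.2}$$
for all $2\le j\le k$ and all $m\ge m_*$. Choose $K\ge10$, and then $m_*$, so that $\mu(E)>0.99$. Put $\varepsilon=1/(8K^2)$. Let $m_0\ge m_*$ be sufficiently large in terms of all these choices.

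Points close enough to $0\in\mathbb J$ have digits $a_1=\dots=a_{m_0}=0$. Choose a finite partition $\mathcal P$ of $Y^k$ on whose atoms all the functions $F(\varphi_{u_i}b(z^j))$ have very small oscillation. We require that every point of $\mathbb J$ within $2Q$ times this oscillation of $0$ has those digits zero.

By the ergodic theorem, there is $E'\subset E$ with $\mu(E')>0.9$ such that, for all large $R$, every orbit starting in $E'$ spends at least $0.98R$ of the time $[0,R]$ in $E$. We may also assume that $\mu|_{E'}$ projects to a measure on $I^k$ with bounded density.

Let $R$ be large, and define $N$ by $L_N\le R<L_{N+1}$. Suppose that $\mathbf z,\mathbf y\in E'$ have an $\varepsilon$-regular matching $(g,A)$ on $[0,R]$. Fix $j\ge2$ and write
$$(z_1,z_2,z_3,z_4)=(z^1,z^j,y^1,y^j),\qquad s_1=s_2=s,\qquad s_3=s_4=g(s).$$
Define
$$p_i(s)=\varphi_{u_i}b(\psi_{s_i}z_i),\qquad W(s)=Q\sum\pm F(p_i(s)).$$

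**Step 2: $W(s)$ is $(3\beta,N)$-sparse for some $s\in A$.** Let $G_0$ be the set of $s\in A$ at which both matched points lie in $E$. Then $|G_0|\ge0.9R$. By the choice of $\mathcal P$, the point $W(s)$ is $(\beta,m_0)$-sparse for $s\in G_0$.

> **Claim.** Let $m\ge m_0$ and $m'=\lceil(1+\beta)m\rceil\le N$. Suppose that $W$ is $(\beta,m)$-sparse on a measurable set $G\subset G_0$. Then $W$ is $(\beta,m')$-sparse on $G$ outside a set of measure at most $60K^2R/(\beta^2m)$.

To prove the claim, take $s\le s'$ in $G$ with $s'-s\le2KL_{m'}$. Put $t_i=t(\psi_{s_i}z_i,s_i'-s_i)$, so that $p_i(s')=\varphi_{t_i}p_i(s)$. Then
$$W(s')=W(s)+v,\qquad v=Q\sum\pm\Phi(p_i(s),t_i)\in E^+.$$
The reparametrization cancels, because $\sum\pm(s_i'-s_i)=0$. So (5.1) and Lemma 4.2(c) give
$$|\langle v,h\rangle|=O(L_{m'}^{\gamma})\le L_{m'}^{\gamma'},\qquad\|v\|_{m'}\le e^{3\beta m'}.$$
Both $W(s)$ and $W(s')$ are $(3\beta,m')$-sparse, and $(1-3\beta)m'\le m$. Lemma 4.4 yields
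$$\|v\|_n\le1/K\qquad(m<n\le m').\tag{5.3}$$

Call a level $n\in(m,m']$ *porous* for $s\in G$ if $[s,s+2KL_n]$ contains an open interval of length $L_n/(2K)$ disjoint from $G$. Such an interval lies in a component $J$ of $\mathbb R\setminus\overline G$, and $s$ is at most $2KL_n$ to the left of $J$.

A bounded component $J$ can occur only when $L_n\le2K|J|$. Since $L_{n+1}\ge2L_n$, it contributes at most $8K^2|J|$ to the integral over $G$ of the number of porous levels. The unbounded component on the right contributes at most $4KR$. So the integral is at most $12K^2R$. Discard those $s$ with more than $\beta^2m/5$ porous levels. Their measure is at most $60K^2R/(\beta^2m)$.

Fix a remaining $s$. Exclude the levels $n\in(m,m']$ that are porous, that have $\|A_n\|>D$, or that are counted in (5.2) for one of the two matched points. Since $m'\le2m$, at most $\frac45\beta^2m$ levels are excluded.

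Let $n$ be any other level in $(m,m']$, and let $t\in[0,K]$. As $n$ is not porous, there is $s'\in G$ with
$$tL_n\le s'-s\le tL_n+L_n/(2K).$$
By (5.1), the corresponding times satisfy
$$|t_i/L_n-t|\le\frac1{2K}+2K\varepsilon+O(L_n^{\gamma-1})\le\frac1K.$$
By (5.3) and Lemma 4.2(b), the hypothesis of Lemma 4.3 holds at $\omega_n$ for the points $p_i(s)$. Hence $\|W(s)\|_n<\delta$, and the $n$-th digit of $W(s)$ vanishes by (4.3).

Thus $W(s)$ has at most $\beta m+\frac45\beta^2m\le\beta m'$ nonzero digits up to level $m'$. This proves the claim.

Iterate the claim, starting from $G_0$ and $m_0$. The values of $m$ grow geometrically, so the total measure lost is $O(K^2R/(\beta^3m_0))$. This is less than $R/2$ for large $m_0$. At the last value $m\le N$, we therefore still have some $s$ with $W(s)$ $(\beta,m)$-sparse. This $W(s)$ is $(3\beta,N)$-sparse.

**Step 3: sparseness restricts $b(y^j)$.** Put $x_i=b(z_i)$. For $x\in I$, let $\mathbf n_N(x)\in\mathbb Z^d$ count the visits from the foot of its tower of level $N$ to $x$. With $s$ from Step 2, set
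$$\mathbf q=\sum\pm\big(\mathbf n_N(x_i)+\mathbf n(z_i,s_i)\big)\in\mathbb Z^d.$$
Each of the four terms counts the visits of an orbit segment that starts in a base of level $N$ and has length $O(R)\le e^{o(N)}L_N$.

By Lemma 4.2(d), $W=W(s)$ has a lift $\tilde W$ with $\|\tilde W\|_N\le e^{o(N)}$ and $\tilde W=Q\mathbf q+O(1)$ in $V$. Write
$$\tilde W=(\tilde W-W^{[N]})+\sum_{n=1}^Na_n+W^{[0]}.$$
The first term is one of $e^{o(N)}$ lattice vectors, the second lies in $\mathcal S^{3\beta}_{0,N}$, and the third is bounded. So the class of $\mathbf q$ in $V$ lies in a set of size at most $e^{\eta N+o(N)}$ that does not depend on $\mathbf z$ or $\mathbf y$.

The same is true of $\mathbf q$ itself. To see this, let $P^0:\mathbb R^d\to\mathcal K$ be the Oseledets projection for the exponent zero. Then $|P^0B_ne_i|\le e^{o(n)}$. Each of the four segments splits into at most $e^{o(N)}$ complete passages through towers of levels at most $N$. Hence $|P^0\mathbf q|\le e^{o(N)}$, which leaves $e^{o(N)}$ possibilities in each class.

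By (5.1) and $\sum\pm s_i=0$,
$$\langle\mathbf q,r\rangle=\sum\pm\langle\mathbf n_N(x_i),r\rangle+O(R^{\gamma_0}).$$
Within a tower, $\langle\mathbf n_N(x),r\rangle$ increases by at least $\min_i r_i$ from one floor to the next. So, given $x_1,x_2,x_3$, the point $x_4=b(y^j)$ is confined to at most $e^{\eta N+o(N)}R^{\gamma_0}$ floors of level $N$. Their total length is at most
$$R^{-1+\gamma_0+\eta/\theta_1+o(1)}.$$

**Step 4: covering.** Fix $\mathbf z\in E'$ and $b(y^1)$, and apply Step 3 for $j=2,\dots,k$. By Fubini's theorem and the density bound, the points of $E'$ that have an $\varepsilon$-regular matching with $\mathbf z$ have $\mu$-measure at most
$$R^{-(k-1)(1-\gamma_0-\eta/\theta_1)+o(1)},$$
uniformly in $\mathbf z$.

By Lemma 2.1, for small fixed $\varepsilon'$ any two points in one $\varepsilon'$-ball have an $\varepsilon$-regular matching. So each such ball meets $E'$ in at most this measure. Therefore
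$$e(\psi^{\times k},\mu)\ge(k-1)(1-\gamma_0-\eta/\theta_1).$$
Let $\eta\to0$. ∎

### 5.2. The upper bounds

Let $\mu$ be an ergodic invariant probability for $\psi^{\times k}$ with absolutely continuous projection to $I^k$. It suffices to consider partitions $\mathcal Q^{k}$, where $\mathcal Q$ is cut out of $Y$ by finitely many vertical and horizontal lines. Fix a small $\zeta>0$.

Suppose first that $f$ is constant on the exchanged intervals. Take as *cut points* the discontinuities of $T$ and the positions of the vertical lines. Label $z\in Y$ by its height to within $\zeta$, and by the itinerary of $b(z)$ relative to the cut points for $\lceil2R\rceil$ steps. There are $O_\zeta(R)$ labels. For large $R$, two points with the same label have $\mathcal Q$-names on $[0,R]$ that differ on a set of measure $O(\zeta R)$.

Take $R=L_n/\zeta$. Flow a point of $Y^k$ for time $O(\zeta R)$, until its first coordinate reaches a base of level $n$. That coordinate then has only $O_\zeta(1)$ possible labels, because a backward orbit of a cut point of length $O(R)$ meets those bases $O(1/\zeta)$ times.

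The labels of the shifted points divide $Y^k$ into $O_\zeta(R^{k-1})$ classes. Any two points in one class are $O(\zeta)$-matchable, by a translation. Since $\zeta$ is arbitrary and $e$ is defined by a lower limit, $e\le k-1$.

For general admissible $f$, add to the cut points the discontinuities of $f_M$, where $M=\lceil R^{2/a}\rceil$. Outside a set of arbitrarily small measure, and for large $R$, each coordinate has bounded height and its base point satisfies
$$S_{\lceil2R\rceil}f>\tfrac32R,\qquad S_{\lceil2R\rceil}|f-f_M|<\zeta.$$
For such points, equal labels give return times that agree to within $3\zeta$. Their names therefore again differ on measure $O(\zeta R)$. Each coordinate has $O_\zeta(R^{1+2/a})$ labels, so $e\le k(1+2/a)$.

### 5.3. Conclusion

By (R1), almost every exchange $T_0$ with permutation $\pi$ induces an exchange $T$ that belongs to an $\omega$ as fixed above. This uses that Rauzy–Veech induction is piecewise projective, hence nonsingular.

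A special flow over $T_0$ is a special flow over $T$. On each interval of $T$, the new roof is a finite sum of translates of the old roof. So it is admissible if the old roof is admissible. It is constant on the exchanged intervals if the old roof is.

For parts 2 and 3, take $\mu$ to be product measure, which is ergodic by weak mixing. For part 2, Lemma 4.1 lets us apply Proposition 5.1 with $r=(1,\dots,1)$ and some $\gamma_0<1$. For part 3, take $r=f$ and $\gamma_0=0$. The upper bounds are given by §5.2.

For part 1, let $\psi$ be the unit suspension of $T_0$. The unit suspension of $T_0^{\times k}$ is $\psi^{\times k}$ restricted to the $k$-tuples of equal height. Its invariant measure is ergodic by (R4). When $\psi$ is represented over $T$, the roof is constant on the exchanged intervals, and this measure has absolutely continuous projection to $I^k$. Proposition 5.1 with $\gamma_0=0$, together with §5.2, gives $e(T_0^{\times k})=k-1$. ∎
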